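# The sharp curve packing inequality and Moser's worm problem in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every set $E\subset\mathbb R^n$ of finite measure we construct an infinite $C^1$ graph all of whose congruent copies meet $E$ in length at most $Cn^{3/2}|E|^{1/n}$. This is optimal, up to the absolute constant $C$, in both the volume and the dimension. It follows that the least volume of a set, convex or not, covering every unit arc in $\mathbb R^n$ is $e^{O(n)}n^{-3n/2}$. It also follows that every Moser family has positive $p$-modulus for all $p>n$, which for $n=2$ was conjectured by Fässler and Orponen. Finally, we show that algebraic arcs cannot be packed into a null set in any dimension, and that the critical modulus exponent for planar $C^\alpha$ arcs is $\min(\alpha+1,4)$.

## 1. Introduction

Throughout, $n\ge2$, $G$ is the isometry group of $\mathbb R^n$, and $|\cdot|$ denotes Lebesgue outer measure. A *unit arc* is a simple arc of length one. For $0<\delta\le1$, let $V_n(\delta)$ be the infimum of $|E|$ over all sets $E\subset\mathbb R^n$ such that every unit arc has a congruent copy meeting $E$ in length at least $\delta$. Moser's worm problem asks for the least volume of a *worm cover*, a set containing a congruent copy of every unit arc. This volume is at least $V_n(1)$.

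A *Moser family* is a family $\mathcal F$ of curves containing a congruent copy of every unit arc. Its $p$-modulus is
$$\operatorname{mod}_p\mathcal F=\inf\Big\{\int\rho^p:\ \rho\ge0\text{ Borel},\ \int_\Gamma\rho\,d\mathcal H^1\ge1\text{ for all }\Gamma\in\mathcal F\Big\}.$$

### Previous results

Segments and circular arcs can be packed into a null set; see [BR, Ki] for circles. Marstrand [M] proved that worm covers have positive measure. He left open the corresponding question for algebraic curves.

The best quantitative results I know of are those of Fässler and Orponen [FO]. In the plane, for every $p>3$, they proved
$$V_2(\delta)\ge c_p\delta^p\qquad\text{and}\qquad\operatorname{mod}_p\mathcal F\ge c_p .$$
They conjectured that the modulus is positive for exponents down to $2$.

In high dimensions, Håstad, Linusson and Wästlund [HLW] constructed worm covers of volume at most $(C\sqrt{\log n})^n n^{-3n/2}$. I know of no previous lower bound of comparable order, even for convex covers. The convex hull of an arc with $n$ equal orthogonal edges gives only $n^{-n}/n!=e^{O(n)}n^{-2n}$. For numerical bounds on convex planar covers see [Ke]; we do not compete with those.

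### New results

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every $E\subset\mathbb R^n$ with $|E|<\infty$, there is a graph $\Gamma$ of a $1$-Lipschitz $C^1$ function $\mathbb R\to\mathbb R^{n-1}$ such that*
$$\mathcal H^1(g\Gamma\cap E)\le Cn^{3/2}|E|^{1/n}\qquad\text{for all }g\in G.$$
*More generally, given countably many sets $E_k$ of finite measure and weights $w_k>0$ with $\sum w_k\le1$, a single such graph satisfies*
$$\mathcal H^1(g\Gamma\cap E_k)\le Cn^{3/2}|E_k|^{1/n}\,\frac{\log(2/w_k)}{w_k}\qquad\text{for all }k\text{ and }g.\tag{1.1}$$

The first inequality is sharp for every dimension and every volume.

**Theorem 2.** *There are absolute constants $c,C>0$ such that*
$$(c\,\delta\,n^{-3/2})^n\le V_n(\delta)\le(C\,\delta\,n^{-3/2})^n .$$
*In particular $V_2(\delta)\asymp\delta^2$. Every worm cover in $\mathbb R^n$ has volume at least $(cn^{-3/2})^n$, and some rectangular box of volume at most $(Cn^{-3/2})^n$ is a worm cover.*

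The next theorem proves the conjecture of [FO] and its analogue in every dimension.

**Theorem 3.** *If $p>n$, every Moser family in $\mathbb R^n$ satisfies*
$$\operatorname{mod}_p\mathcal F\ge\big(c_{p/n}\,n^{-3/2}\big)^n,$$
*where $c_{p/n}>0$ depends only on $p/n$. The same holds if $\mathcal F$ contains a congruent copy of the graph of each $1$-Lipschitz $C^1$ function $[0,1]\to\mathbb R^{n-1}$. For $1\le p\le n$, some Moser family has zero $p$-modulus.*

For a class $\mathcal K$ of regularly parametrized arcs, let $p_n(\mathcal K)$ be the infimum of the $p\ge1$ for which every family containing a congruent copy of each unit arc in $\mathcal K$ has positive $p$-modulus. Let $\mathrm{Poly}$ be the class of arcs with a regular polynomial parametrization.

**Theorem 4.**

*(a) $p_n(\mathrm{Poly})<\infty$. Moreover, every set in $\mathbb R^n$ containing a congruent copy of each polynomial unit arc has outer measure at least $c_n>0$.*

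*(b) $p_n(C^\alpha)\le1+(n-1)\alpha$ for $\alpha\ge1$, with equality for $1\le\alpha\le2$.*

*(c) $p_2(C^\alpha)=\min(\alpha+1,4)$ for $1\le\alpha\le\infty$, and $p_2(\mathrm{Poly})=4$.*

Part (a) answers Marstrand's question on algebraic curves in all dimensions. In the plane the answer can also be extracted from the local smoothing estimates for ellipses of Lee, Lee and Oh [LLO]; our proof is elementary. The upper bound $4$ in (c) uses a theorem of Zahl [Z], which is the only deep result we quote.

### Method

As in [M, FO], the curve is built by perturbation at successive scales. As in [FO], we use randomness and nets of isometries; see also [ABPR] for Lebesgue's covering problem. Two new ingredients give the sharp bound.

First, a union bound over all positions of a long curve loses a logarithm of its length. We construct a net in which each short piece of the curve is relevant to only boundedly many isometries (Lemma 8). We then apply a form of the Lovász local lemma.

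Second, we track a *truncated* average of $1_E$ along the curve. This lets us use exponential moments of order about $n$ against a net of entropy about $n^2$. The resulting bound is $n$ times the radius of a ball of volume $|E|$.

## 2. Tools

In Sections 2–5, $C$ and $c$ are absolute constants. Let $B_r$ be the closed ball of radius $r$ about $0$, and write $x\wedge y=\min(x,y)$.

Let $\mathcal U$ be the class of bounded, nonnegative, compactly supported, upper semicontinuous functions on $\mathbb R^n$. It is preserved by the operators
$$A_rf(x)=\frac1{|B_r|}\int_{B_r}f(x+y)\,dy,\qquad S_rf(x)=\sup_{|y|\le r}f(x+y).$$
Inclusion of balls gives
$$S_\delta A_\ell f\le(1+\delta/\ell)^nA_{\ell+\delta}f.\tag{2.1}$$

Call $\gamma:\mathbb R\to\mathbb R^n$ *flat* if it is $C^1$ and $|\gamma'-e_1|\le1/10$. Its image is then a $1$-Lipschitz $C^1$ graph. Moreover,
$$|\gamma(t)-\gamma(s)|\text{ increases at rate at least }1/2\text{ as }t\text{ moves away from }s.\tag{2.2}$$
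Indeed, the mean $v$ of $\gamma'$ between $s$ and $t$ satisfies $|v|\ge9/10$ and $|v-\gamma'(t)|\le1/5$.

Given $\tau>0$, write $I_i=[i\tau,(i+1)\tau]$ for $i\in\mathbb Z$.

**Lemma 5 (random perturbation).** *For $\ell,\tau>0$ there are independent random variables $W_i$, $i\in\mathbb Z$, and a random smooth map $X:\mathbb R\to B_\ell$ such that:*

- *$X|_{I_i}$ depends only on $(W_i,W_{i+1})$;*
- *each $X(t)$ is uniformly distributed in $B_\ell$;*
- *$|X^{(m)}|\le C_m\ell\tau^{-m}$ for all $m$, with $C_m$ depending only on $m$.*

*Proof.* Take independent Haar distributed elements of $SO(n+2)$. Write them measurably as $\exp W_i$, with $W_i$ skew-symmetric and $\|W_i\|\le\pi$. Fix $\varphi\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. Let $P:\mathbb R^{n+2}\to\mathbb R^n$ be the coordinate projection. For $t\in I_i$ put
$$X(t)=\ell\,P\exp\big(\varphi(t/\tau-i)W_i\big)\exp\big(\varphi(t/\tau-i-1)W_{i+1}\big)e_1 .$$
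This is constant near each $i\tau$, so it is smooth, and the derivative bounds are clear. For each $t$, one of the two independent rotations is Haar distributed, hence so is their product. Finally, $P$ maps the uniform measure on $S^{n+1}$ to the uniform measure on $B_1$. ∎

The next lemma produces a volumetric spanner in the sense of [HK]. The exchange argument is from [BMV].

**Lemma 6.** *Let $Z\subset\mathbb R^n$ be finite and nonempty, and let $m=2n+2$. There are $z_1,\dots,z_m\in Z$, not necessarily distinct, such that each $z\in Z$ equals $\sum b_sz_s$ with $\sum b_s=1$ and $\sum b_s^2\le1$.*

*Proof.* Work in the span of the vectors $v=(z,1)$, $z\in Z$, whose dimension is $d\le m/2$. Choose such vectors $v_1,\dots,v_m$ maximizing $\det M$, where $M=\sum v_sv_s^T$. The numbers $q_s=\langle M^{-1}v_s,v_s\rangle$ sum to $d$, so some $q_s\le1/2$.

For $v=(z,1)$ put $q=\langle M^{-1}v,v\rangle$. Replacing this $v_s$ by $v$ multiplies the determinant by $(1-q_s)(1+q)+\langle M^{-1}v_s,v\rangle^2$. Maximality gives $q\le1$. The numbers $b_s=\langle M^{-1}v,v_s\rangle$, $1\le s\le m$, satisfy $\sum b_sv_s=v$ and $\sum b_s^2=q$. ∎

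**Lemma 7.** *Let $n\le m\le3n$ and $0<\theta\le1$. The $n\times m$ matrices with columns of norm at most $1$ can be partitioned into at most $(C/\theta)^{nm}$ cells of diameter at most $\theta$ in operator norm.*

*Proof.* Let $K$ be the unit ball of the operator norm. A standard Gaussian matrix has expected norm at most $\sqrt n+\sqrt m\le3\sqrt n$, so it lies in $6\sqrt n\,K$ with probability at least $1/2$. Its density is at most $1$. Hence $|K|\ge(c/\sqrt n)^{nm}$.

Take a maximal $\theta/2$-separated set of the matrices in question. The translates of $(\theta/4)K$ centred there have disjoint interiors. They lie in the Hilbert–Schmidt ball of radius $3\sqrt n$, whose volume is at most $(C/\sqrt n)^{nm}$. Compare volumes, and assign each matrix to a nearest centre. ∎

**Lemma 8 (a net of bounded degree).** *Let $\gamma$ be flat, $0<\delta\le\ell\le\tau$, and $\Lambda_0\subset\mathbb Z$ finite. Put $Q_i=\gamma(I_i)+B_\ell$. Suppose $F\subset\mathbb R^n$ is covered by $N\ge1$ balls of radius $\tau$. Then there is a finite list of pairs $(h,\Lambda)$, with $h\in G$ and $\Lambda\subset\Lambda_0$, such that:*

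*(i) For every $g\in G$, some pair satisfies $|gz-hz|\le\delta$ for $z\in\bigcup_{i\in\Lambda}Q_i$, and $gQ_i\cap F=\emptyset$ for $i\in\Lambda_0\setminus\Lambda$.*

*(ii) Each $i$ belongs to $\Lambda$ for at most $D$ pairs, where*
$$\log D=Cn\log(2N)+Cn^2\log(2\tau/\delta).$$

The bound $D$ depends neither on $\Lambda_0$ nor on the diameter of $F$.

*Proof.* Let $Y$ be the set of centres of the balls, and put $z_i=\gamma(i\tau)$, so that $Q_i\subset z_i+B_{3\tau}$. Let $m=2n+2$ and
$$\Lambda(g)=\{i\in\Lambda_0:\operatorname{dist}(gz_i,Y)\le5\tau\}.$$
The pair $(\mathrm{id},\emptyset)$ serves all $g$ with $\Lambda(g)=\emptyset$. To every other $g$ assign a label consisting of:

1. indices $i_1,\dots,i_m\in\Lambda(g)$ given by Lemma 6 for $\{z_i:i\in\Lambda(g)\}$;
2. points $y_1,\dots,y_m\in Y$ with $|gz_{i_s}-y_s|\le5\tau$;
3. the cell containing the matrix with columns $gz_{i_s}-y_s$, in a fixed partition into cells of diameter at most $\delta/2$;
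4. the cell containing the linear part of $g$, in a fixed partition into cells of diameter at most $\delta/(6\tau)$.

By Lemma 7 we can arrange at most $(C\tau/\delta)^{nm+n^2}$ possibilities for the last two items. For each label that occurs, choose one $h$ with that label and list $(h,\Lambda(h))$.

To prove (i), let $h$ be the representative of the label of $g$, and let $i\in\Lambda(g)\cup\Lambda(h)$. Then $z_i=\sum b_sz_{i_s}$ as in Lemma 6. Since isometries are affine, item 3 gives
$$|gz_i-hz_i|=\Big|\sum_s b_s(gz_{i_s}-hz_{i_s})\Big|\le\delta/2 .$$
Item 4 then gives $|gz-hz|\le\delta$ on $Q_i$. If $i\in\Lambda_0$ and $gQ_i$ meets $F$, then $\operatorname{dist}(gz_i,Y)\le4\tau$. So $i\in\Lambda(g)$, and the displayed estimate shows that $i\in\Lambda(h)$.

To prove (ii), fix $i$. If $i,i'\in\Lambda(h)$, then $|z_{i'}-z_i|$ is within $10\tau$ of one of the at most $N^2$ distances between points of $Y$. By (2.2), this confines $i'$ to a set of at most $CN^2$ indices that does not depend on $h$. Hence at most $(CN^2)^mN^m(C\tau/\delta)^{nm+n^2}$ representatives $h$ have $i\in\Lambda(h)$. ∎

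The last tool is a version of the Lovász local lemma [EL]. It uses the conditional estimate emphasized in [HSS]. Its loss is multiplicative, however many variables an event depends on.

**Lemma 9.** *Let $W_i$, $i\in\mathbb Z$, be independent, and let $\nu$ range over a finite set. For each $\nu$ let $x_\nu\in(0,1/2]$, and let $\Lambda_\nu$ be a finite set of integers of the same parity. For $i\in\Lambda_\nu$ let $Y_{\nu,i}\ge0$ be a bounded measurable function of $(W_i,W_{i+1})$. Suppose that $\sum_{\nu:\,i\in\Lambda_\nu}x_\nu\le\beta$ for every $i$. Then, with positive probability, for all $\nu$,*
$$\sum_{i\in\Lambda_\nu}Y_{\nu,i}\le e^{6\beta}\sum_{i\in\Lambda_\nu}\log\mathbb E e^{Y_{\nu,i}}+\log\frac1{x_\nu}.\tag{2.3}$$

*Proof.* Let $\Omega_\nu$ be the event (2.3), and let $\Omega_T=\bigcap_{\mu\in T}\Omega_\mu$. We show by induction on $\#T$ that $\mathbb P(\Omega_T)>0$ and $\mathbb P(\Omega_\nu^c\mid\Omega_T)\le x_\nu$ for $\nu\notin T$.

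Adding the elements of $T\setminus T'$ one at a time, the induction hypothesis gives
$$\mathbb P(\Omega_T)\ge\mathbb P(\Omega_{T'})\prod_{\mu\in T\setminus T'}(1-x_\mu)\qquad(T'\subset T).\tag{2.4}$$
In particular $\mathbb P(\Omega_T)>0$.

Put $Z_i=e^{Y_{\nu,i}}-1\ge0$ for $i\in\Lambda_\nu$. These variables are independent, by the parity assumption. Given $J\subset\Lambda_\nu$, let $T'$ consist of those $\mu\in T$ for which $\Lambda_\mu$ has no element within distance $1$ of $J$. Then $\Omega_{T'}$ is independent of $(Z_i)_{i\in J}$, and $\sum_{T\setminus T'}x_\mu\le3\beta\,\#J$. Since $1-x\ge e^{-2x}$ on $[0,1/2]$, (2.4) yields
$$\mathbb E\Big[\prod_{i\in J}Z_i\,\Big|\,\Omega_T\Big]\le\frac{\mathbb E\big[1_{\Omega_{T'}}\prod_{i\in J}Z_i\big]}{\mathbb P(\Omega_T)}\le\prod_{i\in J}e^{6\beta}\,\mathbb EZ_i .$$
Summing over $J$ gives
$$\mathbb E\big[e^{\sum_iY_{\nu,i}}\mid\Omega_T\big]\le\prod_i(1+e^{6\beta}\mathbb EZ_i)\le\prod_i(1+\mathbb EZ_i)^{e^{6\beta}} .$$
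Markov's inequality completes the induction. ∎

## 3. One scale

**Proposition 10.** *Let $\gamma$ be flat, let $I$ be a bounded interval, and let $\ell,\tau>0$ with $\beta=\ell/\tau\le1/2$. For finitely many $k$, let $f_k\in\mathcal U$, $\varepsilon_k\in(0,1]$ and $w_k,R_k>0$. Put $\delta_k=\varepsilon_k\ell$, and assume*
$$\sum_kw_k\le1,\qquad\|S_{\delta_k}f_k\|_1\le|B_{R_k}|.$$
*Then for some realization $X$ of Lemma 5, the curve $\tilde\gamma=\gamma+X$ satisfies, for all $k$ and $g\in G$,*
$$\int_I(1\wedge f_k)(g\tilde\gamma(t))\,dt\le e^{6\beta}\int_I\big(1\wedge e^{3n\varepsilon_k}A_{\ell+\delta_k}S_{\delta_k}f_k\big)(g\gamma(t))\,dt+\frac{Cn\tau}{\varepsilon_k}\log\frac{2(\tau+R_k)}{w_k\delta_k}.$$

*Proof.* We suppress $k$ from the notation. Put $a=n\varepsilon$ and $L=\log\frac{2(\tau+R)}{w\delta}\ge1$.

**Step 1: level sets.** Let $\lambda_q=e^{-aq}$. For $q\ge1$ put $c_q=\lambda_{q-1}-\lambda_q$ and $F_q=\{f\ge\lambda_q\}$. Then
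$$\sum_{q\ge1}c_q=1,\qquad\sum_{q\ge1}c_q\,aq=\frac a{1-e^{-a}}\le1+a\le2n.\tag{3.1}$$
Choose $q_0$ with $\lambda_{q_0}|I|\le\tau$. From now on we use only those $q\le q_0$ for which $F_q\ne\emptyset$. Telescoping gives
$$1\wedge f\le\lambda_{q_0}+\sum_qc_q1_{F_q},\qquad\sum_qc_qS_\delta1_{F_q}\le e^aS_\delta f.\tag{3.2}$$

Take a maximal subset of $F_q$ with mutual distances greater than $\tau$. The $\delta$-balls about its points are disjoint, and $S_\delta f\ge\lambda_q$ on them. So $F_q$ is covered by at most $e^{aq}(R/\delta)^n$ balls of radius $\tau$. Apply Lemma 8 to $F_q$, with $\Lambda_0=\{i:I_i\cap I\ne\emptyset\}$. The resulting degree bound $D_q$ satisfies
$$\log D_q\le Cn^2L+Cn\,aq.\tag{3.3}$$

**Step 2: choice of $X$.** We apply Lemma 9 with one index $\nu$ for each choice of $k$, of $q$, of a listed pair $(h,\Lambda)$, and of a parity. Let $\Lambda_\nu$ be the part of $\Lambda$ of that parity, and set
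$$x_\nu=\frac{\beta wc_q}{D_q},\qquad Y_{\nu,i}=\frac a\tau\int_{I_i\cap I}S_\delta1_{F_q}(h\tilde\gamma(t))\,dt .$$
For each $i$, the sum of $x_\nu$ over all $\nu$ with $i\in\Lambda_\nu$ is at most $\beta\sum_kw_k\le\beta$. So we may fix a realization $X$ satisfying (2.3) for all $\nu$.

We next estimate the expectations in (2.3). The random variable $S_\delta1_{F_q}(h\tilde\gamma(t))$ takes the values $0$ and $1$, and its mean is
$$u(t)=A_\ell S_\delta1_{F_q}(h\gamma(t)).$$
The functional $Y\mapsto\log\mathbb Ee^Y$ is convex and vanishes at $0$, and $dt/\tau$ has mass at most $1$ on $I_i\cap I$. Therefore
$$\log\mathbb Ee^{Y_{\nu,i}}\le\frac1\tau\int_{I_i\cap I}\log\big(1+(e^a-1)u(t)\big)\,dt\le\frac a\tau\int_{I_i\cap I}1\wedge e^au(t)\,dt.\tag{3.4}$$
The last step uses $u\le1$ and $e^a-1\le ae^a$.

**Step 3: an arbitrary isometry.** Given $g$ and $q$, take $(h,\Lambda)$ from Lemma 8(i). If $i\in\Lambda_0\setminus\Lambda$, then $g\tilde\gamma(I_i)$ misses $F_q$. If $i\in\Lambda$ and $t\in I_i$, then $1_{F_q}(g\tilde\gamma(t))\le S_\delta1_{F_q}(h\tilde\gamma(t))$, and (2.1) gives
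$$u(t)\le e^aA_{\ell+\delta}S_\delta1_{F_q}(g\gamma(t)).$$
Adding (2.3) for the two parities and using (3.4), we obtain
$$\int_I1_{F_q}(g\tilde\gamma)\le e^{6\beta}\int_I\big(1\wedge e^{2a}A_{\ell+\delta}S_\delta1_{F_q}\big)(g\gamma)+\frac{2\tau}a\log\frac{D_q}{\beta wc_q}.$$

Multiply by $c_q$ and sum over $q$. Since $\sum c_q(1\wedge y_q)\le1\wedge\sum c_qy_q$ for $y_q\ge0$, (3.2) gives the stated main term.

For the error, note that $c_q=e^{-aq}(e^a-1)\ge\varepsilon e^{-aq}$ and $\beta\varepsilon=\delta/\tau$. Hence $\log\frac1{\beta wc_q}\le L+aq$. By (3.1) and (3.3), the total error is at most
$$\lambda_{q_0}|I|+\frac{2\tau}a\sum_qc_q\,(Cn^2L+Cn\,aq)\le\frac{Cn^2\tau L}a=\frac{Cn\tau L}\varepsilon.\qquad∎$$

## 4. All scales

**Proposition 11.** *There is an absolute $c_0>0$ such that the following holds. Let $j$ range over $\mathbb Z$, or over the nonnegative integers. Let $\ell_j=2^{-j}$ and $\tau_j=\ell_j/\beta_j$, where $\beta_j>0$ and $\sum\beta_j\le c_0$. For countably many $k$, let $U_k$ be an open set with $|U_k|\le|B_{R_k}|$, let $j_k$ be an index, and let $w_k>0$, with $\sum w_k\le1$.*

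*Then there is a flat curve*
$$\gamma(t)=te_1+\sum_j\big(X_j(t)-X_j(0)\big),\qquad|X_j^{(m)}|\le C_m\ell_j\tau_j^{-m}\quad(m\ge0),\tag{4.1}$$
*such that, for all $k$ and $g\in G$,*
$$|\{t:g\gamma(t)\in U_k\}|\le C\ell_{j_k}\Big(\frac{4R_k}{\ell_{j_k}}\Big)^n+Cn\sum_{i\ge0}(i+1)^2\,\tau_{j_k+i}\log\frac{2(i+1)(\tau_{j_k+i}+R_k)}{w_k\,\ell_{j_k+i}}.\tag{4.2}$$

*Proof.* Choose $c_0\le1/2$ with $C_1c_0\le1/10$. Then all the curves constructed below are flat.

**A finite version.** We first treat finitely many $k$, a bounded interval $I$ of times, and compact sets $K_k\subset U_k$ in place of $U_k$. Choose $J>\max j_k$ so large that $K_k+B_{\ell_J}\subset U_k$ for each $k$. For $j_k\le j<J$ put
$$\varepsilon_{k,j}=\frac1{10(j-j_k+1)^2},\qquad\delta_{k,j}=\varepsilon_{k,j}\ell_j .$$
Define functions in $\mathcal U$, from fine scales to coarse, by
$$f_{k,J}=1_{K_k},\qquad f_{k,j}=e^{3n\varepsilon_{k,j}}A_{\ell_j+\delta_{k,j}}S_{\delta_{k,j}}f_{k,j+1}.$$

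Let $M_{k,j}=\|S_{\delta_{k,j}}f_{k,j+1}\|_1$. Then $M_{k,J-1}\le|U_k|$. By (2.1), for $j_k<j<J$,
$$M_{k,j-1}\le e^{3n\varepsilon_{k,j}}(1+2\varepsilon_{k,j-1})^nM_{k,j}.$$
Since $\sum_j\varepsilon_{k,j}<1/5$, we conclude that
$$M_{k,j}\le e^n|B_{R_k}|\le|B_{3R_k}|.\tag{4.3}$$

Now build curves from coarse scales to fine. Start at $j=\min j_k$ with $\gamma_j(t)=te_1$. Given $\gamma_j$ with $j<J$, apply Proposition 10 with $\ell_j,\tau_j$ to those $f_{k,j+1}$ for which $j_k\le j$, using the parameters $\varepsilon_{k,j}$, $w_k$ and $3R_k$. This gives $\gamma_{j+1}=\gamma_j+X_j$. Set $X_j=0$ at the unused indices.

Fix $g$, and write $T_{k,j}=\int_I(1\wedge f_{k,j})(g\gamma_j(t))\,dt$. By construction,
$$T_{k,j+1}\le e^{6\beta_j}T_{k,j}+\frac{Cn\tau_j}{\varepsilon_{k,j}}\log\frac{2(\tau_j+3R_k)}{w_k\delta_{k,j}}.\tag{4.4}$$
A flat curve spends time at most $5\ell$ in a ball of radius $2\ell$. With $\ell=\ell_{j_k}$, Fubini's theorem and (4.3) therefore give
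$$T_{k,j_k}\le e^{3n/10}\,\frac{5\ell\,M_{k,j_k}}{|B_\ell|}\le5\ell\,(4R_k/\ell)^n .$$
Iterate (4.4), using $\prod e^{6\beta_j}\le e^3$. This bounds $T_{k,J}=|\{t\in I:g\gamma_J(t)\in K_k\}|$ by the right side of (4.2). Since the bound holds for all $g$, we may translate $\gamma_J$ to put it in the form (4.1).

**Passage to the limit.** For $N=1,2,\dots$, apply the finite version to the first $N$ sets, with $I=[-N,N]$ and
$$K_k^N=\{x\in B_N:\operatorname{dist}(x,U_k^c)\ge1/N\}.$$
Call the resulting curve $\gamma^N$. By Arzelà–Ascoli, along a subsequence each $X_j^N$ converges locally uniformly with all its derivatives. Since $\sum\beta_j<\infty$, the curves $\gamma^N$ then converge locally in $C^1$ to a flat curve $\gamma$ of the form (4.1).

If $g\gamma(t)\in U_k$, then $g\gamma^N(t)\in K_k^N$ for all large $N$ in the subsequence. Fatou's lemma gives (4.2). ∎

**Proof of Theorem 1.** It suffices to prove (1.1). First let the $E_k$ be nonempty and open, and define $R_k$ by $|E_k|=|B_{R_k}|$. Choose $j_k\in\mathbb Z$ with $4R_k\le\ell_{j_k}<8R_k$, and put
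$$\beta_j=\frac{c_0}3\sum_k\frac{w_k}{(|j-j_k|+1)^2}.$$
Then $\sum\beta_j\le c_0$, and for $i\ge0$,
$$\tau_{j_k+i}\le C\,2^{-i}(i+1)^2R_k/w_k .$$
The first term of (4.2) is at most $CR_k$, and the logarithm in the sum is at most $C(i+1)\log(2/w_k)$. Hence
$$|\{t:g\gamma(t)\in E_k\}|\le CnR_k\,\frac{\log(2/w_k)}{w_k}.$$
The ball $B_R$ contains a cube of side $2R/\sqrt n$, so $R_k\le\sqrt n\,|E_k|^{1/n}$. As $|\gamma'|\le11/10$, this proves (1.1) for $\Gamma=\gamma(\mathbb R)$.

In general, replace each $E_k$ of positive measure by an open superset of at most twice its measure. Replace each null $E_k$ by a sequence of nonempty open supersets of measure at most $8^{-mn}$, $m\ge1$, with weights $2^{-m}w_k$. The resulting bounds tend to $0$ as $m\to\infty$. ∎

## 5. The worm problem and the modulus

For the upper bound in Theorem 2 we follow [HLW] and iterate a width estimate. The logarithm in their estimate is removed by a Gaussian argument of Nazarov, published in [GW] for curves whose convex hull contains a sphere. We include the short proof.

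We use Šidák's inequality [S]: the Gaussian measure of an intersection of origin-symmetric slabs is at least the product of their measures.

**Lemma 12.** *Every curve of length at most one in $\mathbb R^k$ lies in a slab of width $Ck^{-3/2}$.*

*Proof.* Assume $k\ge2$, and let $\gamma:[0,1]\to\mathbb R^k$ be $1$-Lipschitz with $\gamma(0)=0$. Put $m=\lfloor k/2\rfloor$. Let $\xi$ be a standard Gaussian vector in the orthogonal complement of $\gamma(1/m),\gamma(2/m),\dots,\gamma(1)$. This space has dimension $d\ge k/2\ge m$.

For each $l\ge1$, divide $[0,1]$ into $m2^l$ equal intervals. Require
$$|\langle\xi,v\rangle|\le\frac{Al}{m2^l}$$
for each increment $v$ of $\gamma$ over one of these intervals. If the absolute constant $A$ is large, Šidák's inequality shows that all these requirements hold with probability at least
$$\prod_{l\ge1}\big(1-2e^{-A^2l^2/2}\big)^{m2^l}>e^{-m}.$$
Since $\mathbb P(|\xi|\le\sqrt d/10)\le e^{-d}$, they hold for some $\xi$ with $|\xi|>\sqrt d/10$.

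By binary expansion, each $\gamma(t)$ is the sum of some $\gamma(i/m)$ and at most one increment from each level $l$. Thus $|\langle\xi,\gamma(t)\rangle|\le2A/m$. Divide by $|\xi|$. ∎

**Proof of Theorem 2.** The lower bounds follow by applying Theorem 1 to $E$ and taking a unit subarc of $\Gamma$.

For the upper bounds, apply Lemma 12 to a unit arc, project the arc orthogonally onto a hyperplane parallel to the slab, and repeat. Projection does not increase length. So in suitable orthonormal coordinates the arc lies in a box with sides $Ck^{-3/2}$, $k=1,\dots,n$. This box is a worm cover of volume
$$C^n(n!)^{-3/2}\le(Ce^{3/2}n^{-3/2})^n .$$
Its dilate by $\delta$ covers every arc of length $\delta$, which bounds $V_n(\delta)$. ∎

All our modulus lower bounds start from the same reduction. Suppose $\operatorname{mod}_p\mathcal F<\theta$, and take an admissible $\rho$ with $\int\rho^p<\theta$. For $k\ge1$, Chebyshev's inequality gives open sets
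$$U_k\supset\{\rho>2^{k-3}\},\qquad|U_k|\le v_k:=\theta\,2^{-(k-3)p}.\tag{5.1}$$
We have $\rho\le\frac14+\sum_{k\ge1}2^{k-3}1_{U_k}$. Hence every arc $\Gamma_0$ of length at most $2$ with a congruent copy in $\mathcal F$ satisfies
$$\sum_{k\ge1}2^k\sup_{g\in G}\mathcal H^1(g\Gamma_0\cap U_k)\ge1.\tag{5.2}$$

**Proof of Theorem 3.** Let $s=p/n>1$. Apply (1.1) to the sets $U_k$, with $w_k=1/(k(k+1))$. Let $\Gamma_0$ be a unit subarc of $\Gamma$, or, under the alternative hypothesis, the part of $\Gamma$ over $[0,1]$. Then (5.2) gives
$$1\le Cn^{3/2}\theta^{1/n}\sum_{k\ge1}k^3\,2^{k-(k-3)s}.$$
The series converges, and its sum depends only on $s$. This proves the lower bound.

For $p\le n$, move every unit arc so that it passes through the origin. The function $1_{\{|x|<1/2\}}/(|x|\log(1/|x|))$ lies in $L^p$ and has infinite integral over each such arc. All its positive multiples are admissible, so the modulus is zero. ∎

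## 6. Smooth and algebraic arcs

This section proves Theorem 4. Constants may now depend on $n$ and on the exponents. We keep the notation (5.1), with $\theta$ so small that all $v_k\le1$.

To bound the $p$-modulus from below, it suffices to find, for some fixed $q<p$, a unit arc $\Gamma_0$ in the given class with
$$\sup_g\mathcal H^1(g\Gamma_0\cap U_k)\le Cv_k^{1/q}\log(2/v_k)\qquad\text{for all }k.\tag{6.1}$$
Indeed, (6.1) contradicts (5.2) once $\theta$ is smaller than a constant independent of $\mathcal F$.

### 6.1. The upper bound in (b)

Let $p>1+(n-1)\alpha$. Choose $\alpha'>\alpha$ with $q:=1+(n-1)\alpha'<p$. Apply Proposition 11 with $j\ge0$ and $\tau_j=K2^{-j/\alpha'}$, where $K$ is large enough that $\sum\beta_j\le c_0$. By interpolation,
$$\|X_j\|_{C^\alpha}\le C2^{-j(1-\alpha/\alpha')},$$
so the resulting curve is $C^\alpha$.

Take $|B_{R_k}|=v_k$ and $w_k=2^{-k}$, and choose $\ell_{j_k}$ within a factor $2$ of $v_k^{\alpha'/q}$. Then both $v_k\ell_{j_k}^{1-n}$ and $\tau_{j_k}$ are comparable to $v_k^{1/q}$. The logarithm in (4.2) is at most $C(i+1)\log(2/v_k)$. This gives (6.1).

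### 6.2. The lower bounds in (b) and (c)

Let $1\le\alpha\le2$. Move each $C^\alpha$ unit arc so that it starts at the origin with tangent $e_1$. For all large $m$, it then has length at least $2^{-m}$ in
$$P_m=\{(x_1,x'):|x_1|\le2^{-m},\ |x'|\le m2^{-m\alpha}\}.$$
So $\sum_{m\ge1}2^m1_{P_m}$ has infinite integral over every such arc. This function lies in $L^p$ for $1\le p<1+(n-1)\alpha$, so the $p$-modulus vanishes. This completes (b).

Now let $n=2$ and $2<\alpha\le3$. If the signed curvature of a $C^\alpha$ arc is not constant, it takes a rational value $\kappa$ at an interior point. Move the arc so that near this point it is the graph $y=\kappa x^2/2+O(|x|^\alpha)$. Put
$$P_{\kappa,m}=\{|x|\le2^{-m},\ |y-\kappa x^2/2|\le m2^{-m\alpha}\},\qquad\rho=\sum_{\kappa\in\mathbb Q}b_\kappa\sum_{m\ge1}2^m1_{P_{\kappa,m}},$$
where the $b_\kappa>0$ are summable. Then $\rho\in L^p$ for $1\le p<1+\alpha$, and $\rho$ has infinite integral over each of these arcs.

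The remaining arcs are segments and circular arcs. By [BR, Ki] they can be moved into a Borel null set, on which we set $\rho=\infty$. Hence $p_2(C^\alpha)\ge1+\alpha$. In particular, every subclass of $C^3$ has exponent at least $4$.

### 6.3. Polynomial arcs: proof of (a)

Put $m=12n^2$ and $\eta=1/(m^2+5m)$. For $a\in(\mathbb R^n)^{2m}$ let
$$\gamma_a(t)=\sum_{i=0}^{2m-1}a_it^i,\qquad0\le t\le1.$$
Choose $a$ randomly, with a smooth density supported in a small ball about the coefficient vector $a^0$ of the parabola $2te_1+t^2e_2$. Each $\gamma_a$ is then a regular simple arc of length greater than $1$ and diameter at most $3$. Put $R_0=4+\sqrt n$ and
$$Tf(a)=\sup_{g\in G}\Big|\int_0^1f(g\gamma_a(t))\,dt\Big|.$$

**Lemma 13.** *Let $U$ be an open subset of a ball of radius $R_0$, and let $0<\ell\le1$. Outside an event of probability at most $C\ell^{n+1}$,*
$$T1_U\le TA_\ell1_U+C\ell^\eta .$$

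*Proof.* Let $f=A_{\ell/2}1_U-A_\ell1_U$. It suffices to prove
$$\mathbb P(Tf>C\ell^\eta)\le C\ell^{n+1}.\tag{6.2}$$
Indeed, we can then sum over $\ell,\ell/2,\ell/4,\dots$ and apply Fatou's lemma, because $A_r1_U\to1$ on $U$ as $r\to0$.

Fix $g$ and distinct $t_1,\dots,t_{2m}\in[0,1]$. Put $d_i=\prod_{l\ne i}|t_i-t_l|$. The Lagrange polynomial $L_i$ for these nodes has coefficients $O(1/d_i)$. Adding $yL_i$ to $\gamma_a$ moves $\gamma_a(t_i)$ by $y$ and fixes the values at the other nodes.

Now $f(gx)$ is the average over $y\in B_\ell$ of
$$1_{g^{-1}U}(x+y/2)-1_{g^{-1}U}(x+y).$$
In the expectation of $\prod_if(g\gamma_a(t_i))$, changes of variable in $a$ therefore transfer all $2m$ differences to the smooth density of $a$. The $i$-th difference has step $O(\ell/d_i)$. Hence
$$\Big|\mathbb E\prod_{i=1}^{2m}f(g\gamma_a(t_i))\Big|\le C\prod_{i=1}^{2m}\big(1\wedge\ell/d_i\big).\tag{6.3}$$

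We next reduce to separated intervals, in the spirit of [BG]. Divide $[0,1]$ into intervals $J$ of length $r=1/\lceil\ell^{-\eta}\rceil$, and put $Z_J=\int_Jf(g\gamma_a(t))\,dt$. Let $J_1,\dots,J_m$ be distinct and pairwise nonadjacent.

Expand $\prod Z_{J_i}^2$ as an integral over $t_i,t_i'\in J_i$. The product of the distances from $t_i$ to the other nodes is at least $r^{2m}|t_i-t_i'|$. Keep one factor from each pair in (6.3), and use $1\wedge x\le\sqrt x$. Since $|t-t'|^{-1/2}$ is integrable,
$$\mathbb E\prod_{i=1}^mZ_{J_i}^2\le C(\ell r^{-2m})^{m/2}.$$

Suppose $|\sum_JZ_J|>(2m+1)r$. Since $|Z_J|\le r$, at least $2m$ intervals have $|Z_J|>r^2$, and $m$ of these are pairwise nonadjacent. By Markov's inequality and a union bound, this has probability at most
$$Cr^{-m}r^{-4m}(\ell r^{-2m})^{m/2}\le C\ell^{m/2-1}.$$

Finally, $f$ is $(C/\ell)$-Lipschitz and is supported in a ball of radius $R_0+1$, which we may take to be centred at $0$. Only a fixed compact set of isometries contributes to $Tf$. This set has an $\ell^2$-net with at most $C\ell^{-4n^2}$ elements, and passing to the net changes the integral by $O(\ell)$. Since $m/2-1-4n^2\ge n+1$, a union bound proves (6.2). ∎

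For $|U|\le1$, take $\ell=|U|^{1/(n+1)}$, so that $A_\ell1_U\le C\ell$. With $\sigma=\eta/(n+1)$, we obtain
$$\mathbb P\big(T1_U>C|U|^\sigma\big)\le C|U|.\tag{6.4}$$

Let $U_{k,z}$ be the intersection of $U_k$ with the open ball of radius $R_0$ about $z\in\mathbb Z^n$. Every copy of $\gamma_a$ lies in one of these balls, so
$$T1_{U_k}=\sup_zT1_{U_{k,z}},\qquad\sum_z|U_{k,z}|\le Cv_k.\tag{6.5}$$
By (6.4), outside an event of probability $C\theta$ we have $T1_{U_k}\le Cv_k^\sigma$ for all $k$. For small $\theta$, a unit subarc of some $\gamma_a$ therefore satisfies (6.1) with $q=1/\sigma$.

So for $p>1/\sigma$ the $p$-modulus has a positive lower bound independent of the family. If $E$ contains a copy of each polynomial unit arc, then the indicator of any open superset of $E$ is admissible for the family of these copies. This proves (a).

### 6.4. The exponent 4: end of the proof of (c)

It remains to show that $p_2(\mathrm{Poly})\le4$. We use the three-parameter case of Zahl's main theorem.

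**Theorem** (Zahl [Z]). *Let $h(u;x)$ be a smooth real function of a point $u$ in a $4$-manifold and $x$ in an interval. Suppose that $u\mapsto(h,\partial_xh,\partial_x^2h,\partial_x^3h)$ is a local diffeomorphism for each $x$. Let $\Phi(u)$ be a smooth real-valued submersion. Restrict $u$ to a compact set and $x$ to a compact interval, and let $N_u^\ell$ be the $\ell$-neighbourhood of the graph of $h(u;\cdot)$. Then, for every $\varepsilon>0$ and $0<\ell\le1$,*
$$\Big\|\sup_{\Phi(u)=s}\frac1\ell\int_{N_u^\ell}|f|\Big\|_{L^4(ds)}\le C_\varepsilon\ell^{-\varepsilon}\|f\|_4 .$$

Let $\varrho$ be the radius of curvature of a curve, and let primes denote arclength derivatives. The parabola $y=x^2$ has $\varrho'=6x$, so $\varrho''>0$ on every parabola. Hence $\varrho\varrho''\ne0$ on $\gamma_b$ for all $b$ close to $a^0$.

Fix such a $b$, and consider the curves $g(s\gamma_b)$, with parameter $u=(g,s)$ and $\Phi(u)=s$. Locally, after a rotation, they are graphs $y=h(u;x)$. For fixed $x$, we can take as local coordinates for $u$ the height and slope at $x$, the dilation $s$, and the parameter $t$ of the point above $x$.

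The $3$-jet at $x$ is smoothly equivalent to the height, the slope and the pair $(s\varrho(t),\varrho'(t))$. As a function of $(s,t)$, this pair has nonzero Jacobian because $\varrho\varrho''\ne0$. So Zahl's hypothesis holds.

Cover the relevant compact set of triples $(g,s,t)$ by finitely many such charts. For every open $U$ in a ball of radius $R_0$ and every $0<\ell\le1$, we get
$$\int_{1/2}^2\big(TA_\ell1_U(sb)\big)^4\,ds\le K(b,\varepsilon)\,\ell^{-\varepsilon}|U|.$$

Given $p>4$, fix $q\in(4,p)$ and $\varepsilon>0$ with $\zeta:=1-4/q-\varepsilon/\sigma>0$. Let $b$ range over a neighbourhood of $a^0$ in the sphere $|b|=|a^0|$. The set of $b$ for which the last inequality holds with a given constant $K$ is relatively closed, and these sets exhaust the neighbourhood as $K\to\infty$. Integrating in polar coordinates, we find a fixed event $\Omega$ of positive probability such that, for all such $U$ and $\ell$,
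$$\mathbb E\big[1_\Omega\,(TA_\ell1_U)^4\big]\le C\ell^{-\varepsilon}|U|.\tag{6.6}$$

Now let $U=U_{k,z}$ and $\ell=v_k^{1/\sigma}$. There are two cases.

- If $|U|\le\ell$, then (6.4) gives $T1_U\le Cv_k$ outside an event of probability $C|U|$.
- If $|U|>\ell$, then Lemma 13 gives $T1_U\le TA_\ell1_U+Cv_k$ outside an event of probability $C|U|$.

In the second case we also apply (6.6) and Markov's inequality. In both cases,
$$\mathbb P\big(\Omega\cap\{T1_{U_{k,z}}>Cv_k^{1/q}\}\big)\le C\,v_k^{\zeta-1}|U_{k,z}|.$$
By (6.5), the sum over $z$ and $k$ is at most $C\sum_kv_k^\zeta\le C\theta^\zeta$. For small $\theta$ this is less than $\mathbb P(\Omega)$. So a unit subarc of some $\gamma_a$ satisfies (6.1). This proves $p_2(\mathrm{Poly})\le4$ and, with Sections 6.1 and 6.2, completes the proof of Theorem 4. ∎

The exact value of $p_n(C^\alpha)$ for $n\ge3$ and $\alpha>2$ is not determined here.
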